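# THE EXACT MONODROMY MATRIX AND THE MOBILITY EDGE FOR ALMOST PERIODIC SCHRÖDINGER EQUATIONS IN THE ADIABATIC CASE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We consider a periodic Schrödinger operator perturbed by a slowly varying cosine. Fedotov and Klopp found that its monodromy matrix is asymptotically a trigonometric polynomial of order one. We show that, for almost every small value of the adiabatic parameter, a suitable basis makes it exactly such a polynomial, and that this polynomial has an exact Aubry duality. We then prove their three conjectures: absolute continuity, localization and Cantor structure. We also settle their question about the transition region: the spectral type changes at a single energy.

RÉSUMÉ. Pour un opérateur de Schrödinger périodique perturbé par un cosinus lent, nous construisons une base dont la matrice de monodromie est exactement un polynôme trigonométrique de degré un. Nous démontrons les trois conjectures spectrales de Fedotov et Klopp ainsi que l'unicité du seuil de mobilité dans la première zone.

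## 1. INTRODUCTION AND STATEMENT OF THE MAIN RESULTS

Our subject is the family of operators in $L^2(\mathbb R)$

$$H_z=-\frac{d^2}{dx^2}+V(x)+\alpha\cos(\varepsilon(x+z)),\tag{1.1}$$

where

- $z\in\mathbb R$ labels the operators,
- $V$ is real, bounded, measurable and 1-periodic, and $\alpha>0$,
- $\varepsilon>0$ is small, and $\omega=\varepsilon/2\pi$ is irrational.

We put $\ell=1/\omega$. For $\alpha=1$, this is, up to a translation in $x$, the family studied in [FK1].

### 1.1. The monodromy matrix

1.1.1. Two solutions $\psi_{1,2}(x,z)$ of $H_z\psi=E\psi$ form a *consistent basis* if their Wronskian is a nonzero constant and $\psi_j(x-1,z+1)=\psi_j(x,z)$. We say *consistent up to sign* if a common factor $-1$ is allowed in this relation. In both cases, the vector $\Psi=(\psi_1,\psi_2)^T$ satisfies

$$\Psi(x,z+\ell)=M(z)\Psi(x,z),\qquad M(z+1)=M(z),\qquad \det M=1.$$

This defines the *monodromy matrix* $M$.

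1.1.2. Let $E_1<E_2\le E_3<\dots$ be the ends of the spectral zones of $H^0=-d^2/dx^2+V$, and let $E_0=-\infty$. Denote the Lyapunov exponent and the integrated density of states of $H^0$ by $\gamma_0$ and $N_0$. Fedotov and Klopp assume that, for a fixed $\delta>0$,

$$\alpha=1,\quad E-1\le E_1-\delta,\quad E_1+\delta<E+1<E_2-\delta,\quad E_2<E_3.\tag{1.2}$$

Put $\eta_j=\operatorname{arccosh}(E_j-E)$ for $j=2,3$. Theorems 1.2 and 5.1 of [FK1] give a consistent basis for which

$$M=\begin{pmatrix}a_0&b_0+b_1w\\ c_0+c_1w^{-1}&d_0+d_1w+d_{-1}w^{-1}\end{pmatrix},\qquad w=e^{2\pi i(z-z_0)},\quad z_0\in\mathbb R,\tag{1.3}$$

where, as $\varepsilon\to0$,

$$\begin{gathered}a_0\sim te^{i\Phi},\quad b_0\sim ie^{i\Phi},\quad b_1\sim-it_1,\quad c_0\sim-ie^{i\Phi},\quad c_1\sim it_1,\\ d_{\pm1}\sim-t_1/t,\qquad d_0=(2\cos\Phi+o(1))/t.\end{gathered}\tag{1.4}$$

The error terms depend on $z$. They are uniform for $|\operatorname{Im}\varepsilon z|\le y$, for any fixed $y<\eta_3$. The phase integral $\Phi$ is real, and the tunneling coefficients can be written as

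$$t=\exp\Big(-\frac1\varepsilon\int_0^{2\pi}\gamma_0(E-\cos\xi)\,d\xi\Big),\qquad t_1=\exp\Big(-\ell\int_0^{\eta_2}\big(1-N_0(E+\cosh y)\big)\,dy\Big).\tag{1.5}$$

Dropping the errors leads to the almost Mathieu equation with coupling $t_1/t$. On this ground, section 1.4.4 of [FK1] conjectures:

- pure point spectrum where $t_1>t$, for Diophantine $\omega$ and almost all $z$;
- absolutely continuous spectrum where $t_1<t$, for irrational $\omega$ and almost all $z$;
- Cantor spectrum for irrational $\omega$.

The region where $t_1/t$ crosses 1 is left there as an open question.

### 1.2. The exact form of the monodromy matrix

Fix any zone $\mathcal B=[E_{2n-1},E_{2n}]$. Let $\mathcal J$ be the open interval of those $E$ for which there is $y>0$ with

$$E_{2n-2}<E-\alpha\cosh y<E_{2n-1},\qquad E_{2n}<E+\alpha\cosh y<E_{2n+1}.\tag{1.6}$$

For $n=1$, it contains all the energies (1.2). Throughout, $J\subset\mathcal J$ is a fixed compact interval. Set

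$$\Lambda_0(E)=\frac1{2\pi}\int_0^{2\pi}\gamma_0(E-\alpha\cos\xi)\,d\xi-\int_{\mathcal B}\operatorname{arccosh}\max\Big(1,\frac{|E-s|}{\alpha}\Big)\,dN_0(s).\tag{1.7}$$

Under (1.2), Fubini's theorem gives $e^{\ell\Lambda_0}=t_1/t$. Let $\|\cdot\|_{\mathbb Z}$ be the distance to $\mathbb Z$, and let $\beta(\omega)=\limsup_{k\to\infty}k^{-1}\log\|k\omega\|_{\mathbb Z}^{-1}$. This number vanishes for almost all $\omega$, including all Diophantine ones.

**Theorem 1.1.** *There are $\varepsilon_0,\beta_0,c>0$ and, for $\varepsilon<\varepsilon_0$, real analytic functions $\Lambda_\varepsilon$ satisfying*

$$\|\Lambda_\varepsilon-\Lambda_0\|_{C^2(J)}=O(\varepsilon^2),\tag{1.8}$$

*with the following property. If $\beta(\omega)<\beta_0$ and $E\in J$, there is a basis, consistent up to sign and analytic for $|\operatorname{Im}z|<c/\varepsilon$, whose monodromy matrix is either*

$$M=\begin{pmatrix}e^{i\theta}\cosh b&\sinh b\\ \sinh b&e^{-i\theta}\cosh b\end{pmatrix}\begin{pmatrix}\cosh a&w\sinh a\\ w^{-1}\sinh a&\cosh a\end{pmatrix},\qquad \sinh a\,\sinh b=\lambda,\tag{I}$$

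*or*

$$M=\begin{pmatrix}F-\lambda(w+w^{-1})&-1\\1&0\end{pmatrix}.\tag{II}$$

*Here $w=e^{2\pi i(z-z_0)}$, the constants $z_0,\theta,F$ are real, $a,b>0$, and $\lambda=e^{\ell\Lambda_\varepsilon(E)}$. For real $z$, the two basis solutions are complex conjugate in case* (I) *and real in case* (II).

We call $\lambda$ the *coupling* of $M$. Under (1.2), one has $\lambda=(t_1/t)(1+O(\varepsilon))$. For these energies, the higher harmonics can also be removed while keeping all of (1.4).

**Theorem 1.2.** *Assume (1.2). There is $c>0$ such that, if $\varepsilon$ is small and*

$$\|k\ell\|_{\mathbb Z}\ge e^{-c\ell k}\quad\text{for all }k\ge1,\tag{1.9}$$

*then some consistent basis has a monodromy matrix (1.3) whose eight coefficients are independent of $z$ and satisfy (1.4).*

The values $\varepsilon\in(0,\varepsilon_1)$ violating (1.9) have total measure $O(e^{-c/\varepsilon_1})$.

### 1.3. Spectral results

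Let $\Sigma$, $L(E)$ and $N(E)$ be the spectrum, the Lyapunov exponent and the integrated density of states of (1.1).

**Theorem 1.3.** *There is $\varepsilon_0>0$, depending only on $V$, $\alpha$ and $J$, such that the following holds for all $\varepsilon<\varepsilon_0$ with $\omega\notin\mathbb Q$.*

1. *$L(E)=\max(0,\Lambda_\varepsilon(E))$ for all $E\in\Sigma\cap J$.*
2. *For almost all $z$, the spectrum of $H_z$ is purely absolutely continuous in $\{\Lambda_\varepsilon<0\}$ and purely singular in $\{\Lambda_\varepsilon\ge0\}$.*
3. *If $\omega$ is Diophantine, then, for almost all $z$, the spectrum in $\{\Lambda_\varepsilon\ge0\}$ is pure point, with exponentially decaying eigenfunctions.*
4. *$\Sigma\cap J$ is nowhere dense.*
5. *If $\omega$ is Diophantine, every $E\in\Sigma\cap J$ with $N(E)\in\mathbb Z+\omega\mathbb Z$ and $\Lambda_\varepsilon(E)\neq0$ is an end of an open gap.*

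Since $\Sigma$ has no isolated points, statements 2–4 contain the three conjectures. The next result answers the open question.

**Corollary 1.4.** *For small $\varepsilon$, the function $\Lambda_\varepsilon$ is strictly concave on $J$, so it has at most two zeros. For the first zone, it is strictly decreasing. In that case, if $\Lambda_0$ vanishes at an interior point $E_c^0$ of $J$, there is an energy*

$$E_c(\varepsilon)=E_c^0+O(\varepsilon^2)$$

*such that, for almost all $z$, the spectrum in $J$ is purely absolutely continuous above $E_c(\varepsilon)$ and purely singular below it. For Diophantine $\omega$, it is pure point below $E_c(\varepsilon)$.*

Such a transition occurs for every $V$ with $E_2<E_3$. Indeed, for $\alpha=(E_2-E_1)/2$, both terms in (1.7) vanish at $E=(E_1+E_2)/2$. Truncated Bloch waves show that each point of $\mathcal B+[-\alpha,\alpha]$ lies within $o(1)$ of $\Sigma$, so there is spectrum on both sides of $E_c(\varepsilon)$. The point $E_c(\varepsilon)$ itself may lie in a gap. We do not decide whether a gap can collapse there.

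### 1.4. Earlier work and the ideas of the proofs

1.4.1. Fedotov and Klopp later gave sufficient conditions for the presence of absolutely continuous and of singular spectrum, and used them to define *asymptotic* mobility edges [FK2]. They treated other energy ranges in [FK3, FK4]. These results yield singular spectrum, or absolute continuity of most of the spectrum, away from the transition. Exact mobility edges are known for certain solvable lattice models [W].

In the terminology of Ge, Jitomirskaya and You [GJY1], section 3 shows that the energies in $J$ are of *type I*. For discrete Schrödinger operators of type I, one knows Cantor spectrum [GJY1], localization [GJ] and the opening of noncritical gaps [LXZ, Ge]. Cantor spectrum is also known for discrete analytic operators wherever the exponent is positive [GJY2]. These theorems concern operators on $\ell^2(\mathbb Z)$ and do not cover (1.1). We know of no earlier version of Theorem 1.1, although hidden dualities were observed numerically in [GACR].

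1.4.2. Condition (1.6) provides a complex strip without branch points in which the equation can be diagonalized. We use this strip and its mirror image to extend the solution bundle to the Riemann sphere, in the manner of Birkhoff's theory of $q$-difference equations [B]. The monodromy matrix then becomes rational.

The formula for $L$ rests on Avila's global theory [A1]. The duality of section 5 resembles that of [CFO]. Deducing localization from dual reducibility is an idea of [YZ, AYZ, JK], and statement 5 uses Puig's argument [P]. For statement 4, we begin, as in [AJ, GJY1, GJY2], with an analytic continuation of Kotani type across a hypothetical interval of spectrum. We conclude by a subharmonicity argument that needs neither duality nor reducibility.

## 2. PERIODIC OPERATORS AND QUASI-PERIODIC COCYCLES

This section gathers the known results that we need, together with three simple lemmas.

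### 2.1. The periodic operator

For $\mathcal E\notin\sigma(H^0)$, let $\mu_0(\mathcal E)$ be the Floquet multiplier with $|\mu_0|>1$. It is holomorphic, $\log|\mu_0|=\gamma_0$, and (see [JM])

$$\frac{\mu_0'(\mathcal E)}{\mu_0(\mathcal E)}=\int\frac{dN_0(s)}{\mathcal E-s}.\tag{2.1}$$

Each zone has $dN_0$-measure one.

### 2.2. Cocycles

2.2.1. Let $h$ be irrational, and let $A(\xi)\in SL(2,\mathbb C)$ be 1-periodic and analytic in a strip. Put $A_n(\xi)=A(\xi+(n-1)h)\cdots A(\xi)$, $A_{-n}(\xi)=A_n(\xi-nh)^{-1}$, and

$$L(A,y)=\lim_{n\to\infty}\frac1n\int_0^1\log\|A_n(\xi+iy/2\pi)\|\,d\xi.$$

A *conjugacy* replaces $A$ by $G(\xi+h)^{-1}A(\xi)G(\xi)$.

By [A1], the function $L(A,\cdot)$ is convex and piecewise affine, with integer slopes. If $L(A,y_0)>0$, then $A$ is uniformly hyperbolic at height $y_0$ if and only if $L(A,\cdot)$ is affine near $y_0$.

In the uniformly hyperbolic case, let $\Pi(\xi)$ be the projection on the stable line along the unstable one. It is holomorphic in $\xi$ and in parameters, and $L$ is pluriharmonic in parameters. One has $\|A_n\Pi\|=e^{-nL+o(n)}$ uniformly. For traceless $X(\xi)$ and real $s$,

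$$\frac{d}{ds}L(Ae^{sX},y)\Big|_{s=0}=-\operatorname{Re}\int_0^1\operatorname{tr}(\Pi X)(\xi+iy/2\pi)\,d\xi.\tag{2.2}$$

**Lemma 2.1.** *Let $A=\begin{pmatrix}p&r\\r'&p'\end{pmatrix}$ satisfy $|p'|\le\vartheta|p|$ and $|r|,|r'|\le\delta|p|$ in a horizontal strip, with $\vartheta<1$. If $\delta\le\delta(\vartheta)$, a periodic holomorphic conjugacy $I+O(\delta)$ of determinant one makes $A$ diagonal, with first entry $p(1+O(\delta^2))$. The estimates are independent of $h$, and holomorphic dependence on parameters is preserved.*

*Proof.* The lines spanned by $(1,s)$ and $(s',1)$ are invariant if

$$s(\xi+h)=\frac{r'+p's(\xi)}{p+rs(\xi)},\qquad s'(\xi)=\frac{p's'(\xi+h)-r}{p-r's'(\xi+h)}.$$

Both are fixed point equations for contractions of a ball of radius $O(\delta)$ in the bounded periodic holomorphic functions. Take these two vectors as columns, and divide the second by $1-ss'$. The first diagonal entry is $p+rs$. ∎

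A real cocycle is *subcritical* if $L(A,y)=0$ for all small $|y|$.

**Lemma 2.2.** *Let $A$ be real on $\mathbb R$, and let $L(A,y)=\Lambda+y$ on an interval of positive $y$. If $A$ is not uniformly hyperbolic on $\mathbb R$, then $L(A,0)=\max(0,\Lambda)$. If moreover $\Lambda<0$, then $A$ is subcritical.*

*Proof.* The function $L(A,\cdot)$ is even, and between 0 and the given interval its slopes are 0 or 1. So it equals $\max(L(A,0),\Lambda+|y|)$ there, and $L(A,0)\ge\Lambda$. If $L(A,0)>\max(0,\Lambda)$, it is a positive constant near $y=0$, which implies uniform hyperbolicity. ∎

The lemma applies to (I) and (II) with $\Lambda=\log\lambda$. Indeed, as $w\to0$, the matrix $wM$ tends to a matrix of rank one whose trace has modulus $\lambda$. Lemma 2.1 gives $L(M,y)=\log\lambda+y+o(1)$ as $y\to\infty$, and the error vanishes for large $y$ because the slopes are integers.

2.2.2. A continuous real cocycle homotopic to a constant has a fibered rotation number $\rho$, measured in radians, which depends continuously on the cocycle. We allow conjugacies with $G(\xi+1)=\pm G(\xi)$. They preserve $\rho$ up to sign and modulo $\pi(\mathbb Z+h\mathbb Z)$.

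Call $\rho$ *resonant* if it lies in $\pi(\mathbb Z+h\mathbb Z)$. This is so for uniformly hyperbolic cocycles. Call $\rho$ *Diophantine* if $\|\rho/\pi-kh\|_{\mathbb Z}\ge c(1+|k|)^{-\tau}$ for some $c,\tau>0$ and all $k\in\mathbb Z$. Almost every $\rho$ is Diophantine.

**Theorem R.** *Let $A$ be real analytic and subcritical.*

(a) *If $\rho$ is Diophantine, then $A$ is analytically conjugate to a cocycle of rotations.*

(b) *If $h$ is Diophantine and $\rho$ is Diophantine or resonant, then $A$ is analytically conjugate to a constant.*

This combines Avila's theorem that subcritical cocycles are almost reducible [A2, A3] with the local theorems of [AFK, HY, YZ] for (a) and of [E, HA] for (b). We use it only for statements 2, 3 and 5 of Theorem 1.3.

### 2.3. The family (1.1)

2.3.1. Put $\varphi=\varepsilon z$. Let $T(\varphi)$ be the transfer matrix of $H_z\psi=E\psi$ from $x=0$ to $x=1$. It is entire in $(\varphi,E,\varepsilon)$ and $2\pi$-periodic in $\varphi$. In the variable $\varphi/2\pi$, it is a cocycle of frequency $\omega$. Write $L(E,y)$ for its exponent at $\operatorname{Im}\varphi=y$, so that $L(E)=L(E,0)$.

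We use the following standard facts [JM, Jo, CL, S].

- $E\notin\Sigma$ if and only if $T$ is uniformly hyperbolic on $\mathbb R$.
- $N$ is continuous, $\operatorname{supp}dN=\Sigma$, and $\rho(T)=\pm\pi N$. The function $L$ is subharmonic, with $\Delta L=2\pi\,dN$.
- A set of $dN$-measure zero has spectral measure zero for almost all $z$.
- The spectral measure is carried by the energies admitting a polynomially bounded solution. It is absolutely continuous on the set where all solutions are bounded. For almost all $z$, it is singular on $\{L>0\}$.

2.3.2. Given a basis consistent up to sign, let $C(z)$ be the matrix whose columns are the Cauchy data of $\psi_2$ and $-\psi_1$ at $x=0$. The definitions of 1.1.1 become

$$C(z+1)=\pm T(\varepsilon z)C(z),\qquad C(z+\ell)=C(z)M(z)^{-1},\qquad \det C=\text{const}\neq0.\tag{2.3}$$

We regard $M$ as a cocycle of frequency $\ell$. Note that $\ell$ is Diophantine if $\omega$ is. The next lemma is a form of the reduction in [FK1, section 6.1].

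**Lemma 2.3.** *Let $C$ be real and continuous on $\mathbb R$. Then $M$ is homotopic to a constant, and*

$$\rho(M)=\pm\pi\ell N(E)\mod\pi(\mathbb Z+\ell\mathbb Z).\tag{2.4}$$

*The solution with Cauchy data $C(z)v$ is polynomially bounded (resp. exponentially decaying) if and only if the sequence $M_n(z)v$, $n\in\mathbb Z$, is.*

*Proof.* We may assume $\det C=1$. Lift $C$ and $T$ to the universal cover of $SL(2,\mathbb R)$. The lift of $T$ is periodic, because $T$ is the time-one map of a differential equation periodic in $\varphi$. The first relation (2.3) lifts up to a constant central factor. Hence the lift of $M(z)=C(z+\ell)^{-1}C(z)$ is 1-periodic. Next,

$$T_m(\varepsilon z)C(z)=\pm C(z+m-n\ell)M_{-n}(z).$$

This identity and its lift, taken with $|m-n\ell|\le\ell$, give the remaining statements. ∎

## 3. DIAGONALIZATION IN A COMPLEX STRIP

### 3.1. The splitting

Fix $E_*\in\mathcal J$ and a number $y_*$ satisfying (1.6) at $E_*$.

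**Proposition 3.1.** *There are a disc $D$ centered at $E_*$ and numbers $0<y_1<y_*<y_2$ such that, for small real $\varepsilon$ of either sign, $E\in D$ and $y_1<\operatorname{Im}\varphi<y_2$,*

$$Q(\varphi+\varepsilon)^{-1}T(\varphi)Q(\varphi)=\operatorname{diag}(\mu,\mu^{-1}),\qquad\mu=e^{-i\varphi+g(\varphi)}.\tag{3.1}$$

*Here $Q\in SL(2,\mathbb C)$ and $g$ are holomorphic in $(\varphi,E)$ and $2\pi$-periodic in $\varphi$. Uniformly on $D$, the mean value of $g$ is*

$$g_0(E)=G_0(E)+\varepsilon G_1(E)+O(\varepsilon^2),$$

*where $G_0,G_1$ are holomorphic. For real $E$, one has $\operatorname{Re}G_0=\Lambda_0$ and $\operatorname{Re}G_1=0$.*

*Proof.* As $\xi$ runs over a period, the point $E_*-\alpha\cos(\xi+iy_*)$ describes an ellipse clockwise. It meets $\mathbb R$ only at $E_*\pm\alpha\cosh y_*$. By (1.6), it avoids $\sigma(H^0)$ and encloses the zone $\mathcal B$ and no other. This persists for $(E,y)$ near $(E_*,y_*)$. By (2.1), the function $\log\mu_0(E-\alpha\cos\varphi)+i\varphi$ is then periodic.

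At $\varepsilon=0$, the eigenvalues of $T(\varphi)$ are $\mu_0(E-\alpha\cos\varphi)^{\pm1}$. Holomorphic line bundles on the product of an annulus and a disc are trivial. So there is a periodic holomorphic matrix of eigenvectors $Q_0$ with $\det Q_0=1$.

The matrix $Q_0(\varphi+\varepsilon)^{-1}TQ_0(\varphi)$ has off-diagonal entries $O(\varepsilon)$. Its first entry $p=\mu_0+O(\varepsilon)$ is holomorphic in $\varepsilon$. Lemma 2.1 gives (3.1) with $\mu=p(1+O(\varepsilon^2))$, and hence the expansion of $g_0$, with

$$\operatorname{Re}G_0(E)=\frac1{2\pi}\int_0^{2\pi}\gamma_0(E-\alpha\cos(\xi+iy_*))\,d\xi.\tag{3.2}$$

Let $E$ be real, and put $\eta(s)=\operatorname{arccosh}\max(1,|E-s|/\alpha)$. For $y\ge0$, the mean of $\log|E-s-\alpha\cos(\xi+iy)|$ is $\log(\alpha/2)+\max(y,\eta(s))$. By (2.1), the mean (3.2) exceeds the corresponding mean at height 0 by $\int_{\mathcal B}(y_*-\eta)\,dN_0$. Therefore the mean of $\log|\mu_0|$ at height $y_*$ is $\Lambda_0+y_*$.

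Since $|e^{-i\varphi}|=e^{y_*}$ on this line, the term $y_*$ must be subtracted from the right-hand side of (3.2) when $g$ is normalized as in (3.1). With this normalization, which we use from now on,

$$\operatorname{Re}G_0(E)=\frac1{2\pi}\int_0^{2\pi}\gamma_0(E-\alpha\cos(\xi+iy_*))\,d\xi-y_*=\Lambda_0(E).\tag{3.3}$$

Formula (3.1) shows that

$$L(E,y)=y+\operatorname{Re}g_0(E),\qquad y_1<y<y_2,\quad E\in D.\tag{3.4}$$

For real $E$, the substitution $(\varphi,\varepsilon)\mapsto(-\bar\varphi,-\varepsilon)$ preserves $\operatorname{Im}\varphi$ and replaces $T$ by $\overline T$. So $L(E,y)$ is even in $\varepsilon$, and $\operatorname{Re}G_1=0$. ∎

### 3.2. The function $\Lambda_\varepsilon$

Put $\Lambda_\varepsilon(E)=\frac12\big(g_0(E)+\overline{g_0(\bar E)}\big)$. For real $E$, it equals $L(E,y_*)-y_*$. This does not depend on $y_*$, because a convex function with slope 1 at two points is affine between them. Covering $J$ by finitely many discs defines $\Lambda_\varepsilon$ near $J$. Proposition 3.1 and the Cauchy estimates give (1.8).

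Differentiate (3.3) using (2.1). The mean of $(E-s-\alpha\cos(\xi+iy_*))^{-1}$ vanishes when $s$ is inside the ellipse. When $s$ is outside, it can be computed at height 0. Hence

$$\Lambda_0'(E)=\int_{\sigma(H^0)\setminus\mathcal B}\frac{\operatorname{sgn}(E-s)}{\sqrt{(E-s)^2-\alpha^2}}\,dN_0(s).\tag{3.5}$$

The integrand has a negative derivative in $E$, so $\Lambda_0''<0$. For the first zone, also $\Lambda_0'<0$. By (1.8), the function $\Lambda_\varepsilon$ has the same properties for small $\varepsilon$. Thus Corollary 1.4 follows from Theorem 1.3.

## 4. COMPUTATION OF THE MONODROMY MATRIX

Subsections 4.1–4.3 prove Theorem 1.1, and subsection 4.4 proves Theorem 1.2. The energy is real and fixed. We write $w=e^{2\pi iz}$, $q=e^{2\pi i\ell}$ and $f^*(z)=\overline{f(\bar z)}$.

### 4.1. A bundle on the Riemann sphere

4.1.1. Let $\beta(\omega)<\beta_0$, where $\beta_0\le(y_2-y_1)/3$ for each disc of the covering. Fourier series give a periodic holomorphic solution of

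$$f_1(\varphi+\varepsilon)-f_1(\varphi)=g(\varphi)-g_0$$

in the strip $y_1+\beta_0<\operatorname{Im}\varphi<y_2-\beta_0$. In terms of $z$, write this strip as $Y_1<\operatorname{Im}z<Y_2$. Set

$$f(z)=-\tfrac{i\varepsilon}2z(z-1)+g_0z+f_1(\varepsilon z),\qquad P(z)=Q(\varepsilon z)\operatorname{diag}(e^{f(z)},e^{-f(z)}).$$

Then $\det P=1$, and (3.1) gives

$$P(z+1)=T(\varepsilon z)P(z),\qquad P(z+\ell)=P(z)\operatorname{diag}(\nu/w,\;w/\nu),\tag{4.1}$$

where $\nu=e^{\ell g_0-i\pi(\ell-1)}$. In particular, $|\nu|=\lambda$. The matrix $P^*$ plays the same role in the mirror strip.

4.1.2. The identification $(z,v)\sim(z+1,T(\varepsilon z)v)$ defines a holomorphic bundle of rank two on the annulus $\{|\operatorname{Im}z|<Y_2\}/\mathbb Z$. Extend it over $w=0$ and $w=\infty$ by declaring $P$ and $P^*$ to be holomorphic frames on the discs $\operatorname{Im}z>Y_1$ and $\operatorname{Im}z<-Y_1$.

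A global section is thus a holomorphic solution of $e(z+1)=T(\varepsilon z)e(z)$ such that $P^{-1}e$ and $(P^*)^{-1}e$ extend holomorphically to the respective discs. The map $e\mapsto e^*$ is an antilinear involution on sections.

The determinant trivializes the determinant bundle. By the Birkhoff–Grothendieck theorem, our bundle is isomorphic to $\mathcal O(m)\oplus\mathcal O(-m)$ for some $m\ge0$.

### 4.2. The case $m=0$

4.2.1. The space of sections has dimension two and has a basis fixed by $*$. This basis forms a matrix $C=C^*$ with constant nonzero determinant, and so defines a real consistent basis.

Near $w=0$, we have $C=PG(w)$ with $G$ holomorphic and invertible. By (2.3) and (4.1),

$$M=G(qw)^{-1}\operatorname{diag}(w/\nu,\;\nu/w)\,G(w).$$

The situation at $w=\infty$ is symmetric. So $M$ is rational, with simple poles at 0 and $\infty$ only:

$$M=M^{(-1)}w^{-1}+M^{(0)}+M^{(1)}w,\qquad M^{(1)}=\overline{M^{(-1)}}.$$

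The matrix $M^{(-1)}$ has rank one and trace $\nu$. Let $k$ span the kernel of $M^{(1)}$.

4.2.2. Suppose that $k$ can be chosen real. Then $k'=Mk$ is a constant real vector. It is not parallel to $k$, since otherwise $\operatorname{tr}M$ would be constant. In the basis $(-k',k)$, the second column of $M$ is $(-1,0)^T$. As $\det M=1$, we obtain (II).

4.2.3. Otherwise, pass to the basis $(k,\bar k)$. Then $M\in SU(1,1)$ for $|w|=1$, and its first column is $u+v/w$ with constant vectors $u$ and $v\neq0$. This column has square 1 for the invariant Hermitian form of signature $(1,1)$. Hence

$$\langle u,v\rangle=0,\qquad\langle u,u\rangle+\langle v,v\rangle=1.$$

Suppose $\langle v,v\rangle>0$. Choose $B\in SU(1,1)$ with first column proportional to $v$. The upper left entry of $B^{-1}M$ is then a nonzero multiple of $1/w$. So $M$ is not homotopic to a constant, contrary to Lemma 2.3.

Therefore $\langle u,u\rangle>0>\langle v,v\rangle$. There are $B\in SU(1,1)$, $a>0$ and $\chi\in\mathbb R$ with

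$$u=\cosh a\,B(1,0)^T,\qquad v=e^{i\chi}\sinh a\,B(0,1)^T.$$

A matrix in $SU(1,1)$ is determined by its first column. So, up to a real translation of $z$, the matrix $M$ is $B$ times the second factor in (I).

A constant diagonal unitary conjugation makes the off-diagonal entries of $B$ nonnegative, and it only translates $z$ in the second factor. We obtain (I), and $\sinh a\sinh b=|\operatorname{tr}M^{(1)}|=\lambda$.

### 4.3. The case $m\ge1$

All global sections now lie in $\mathcal O(m)$. Let $e_0$ be one that vanishes only at $w=\infty$. Then $e_0^*=c\,w^me_0$ with $|c|=1$. The function $e=c^{1/2}e^{i\pi mz}e_0$ has no zeros for finite $z$, and

$$e^*=e,\qquad e(z+1)=(-1)^mT(\varepsilon z)e(z).$$

Near $w=0$, it has the form $e=e^{i\pi mz}Pv(w)$ with $v$ holomorphic and $v(0)\ne0$.

By (4.1), the periodic function $d=\det(e(z+\ell),e(z))$ is $O(w^{m-1})$ at $w=0$. By symmetry it is bounded at infinity, so it is constant.

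Suppose $d=0$. Then $e(z+\ell)=\kappa(w)e(z)$, where $\kappa$ is rational and has no zeros or poles in $\mathbb C\setminus\{0\}$. Being real on the unit circle, $\kappa$ is constant. We get

$$e^{i\pi m\ell}\operatorname{diag}(\nu/w,\;w/\nu)\,v(qw)=\kappa v(w).$$

Comparing the orders of vanishing at $w=0$ in each component gives $v\equiv0$, a contradiction.

Thus $d\ne0$ and $m=1$. The solutions with Cauchy data $e(z)$ and $e(z-\ell)$ form a real basis, consistent up to sign. Since $d$ is constant,

$$e(z+\ell)+e(z-\ell)=s(w)e(z),$$

where $s$ is holomorphic in $\mathbb C\setminus\{0\}$ and real on the unit circle. By (4.1), $s=\nu e^{i\pi\ell}/w+O(1)$ at $w=0$. So the monodromy matrix is (II). Theorem 1.1 is proved. ∎

### 4.4. Proof of Theorem 1.2

We repeat the construction with estimates, starting from the matrix (1.3) of [FK1] and its variable $w$. We use the submultiplicative norm

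$$|X|_t=\max\big(|X_{11}|+|X_{12}|/t,\ |X_{22}|+|X_{21}|/t\big).$$

4.4.1. Choose $y$ and $c$ with $\eta_2<y-3c<y+3c<\eta_3$, and put $R=e^{\ell y}$. By (1.5), $t_1\ge e^{-\ell\eta_2}$. So $t_1|w|\to\infty$ in the ring $e^{-3c\ell}<|w|/R<e^{3c\ell}$. There, (1.4) gives

$$M=-\frac{t_1w}{t}\,Z\big(\operatorname{diag}(0,1)+o(1)\big)Z^{-1},\qquad Z=\begin{pmatrix}1&it\\0&1\end{pmatrix},$$

with the error measured in $|\cdot|_t$.

Lemma 2.1, with the coordinates exchanged and $\delta=o(t)$, diagonalizes $Z^{-1}MZ$. The large entry becomes $-(t_1/t)we^{g}$ with $g=o(1)$. By (1.9), the solution of $f(qw)-f(w)=g-g_0$ with zero mean is $o(1)$ for $e^{-c\ell}<|w|/R<e^{c\ell}$.

In this smaller ring, we have therefore found $K_+=I+o(1)$ with $\det K_+=1$ and

$$K_+(qw)^{-1}MK_+(w)=Z\operatorname{diag}\big((\nu_+w)^{-1},\;\nu_+w\big)Z^{-1},\qquad\nu_+=\text{const}.$$

Replacing $w$ by $1/w$ and $Z$ by $Z^T$ gives a matrix $K_-$ with the analogous properties near $|w|=1/R$.

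4.4.2. Consider the equation

$$G=I+\big[(I-K_+^{-1})G\big]_{>0}+\big[(I-K_-^{-1})G\big]_{<0}.$$

The brackets select the positive powers of $w$ on $|w|=R$ and the negative powers on $|w|=1/R$, respectively. The right-hand side is a contraction for the norm $\sum_k|G_k|_tR^{|k|}$ of Laurent series. So there is a solution $G=I+o(1)$.

The matrices $K_+^{-1}G$ and $K_-^{-1}G$ extend holomorphically to the outer and the inner disc, respectively. Hence $\det G$ is a nonzero constant, and the basis $G^{-1}\Psi$ is consistent. As in 4.2.1, its monodromy matrix $\tilde M=G(qw)^{-1}MG(w)$ is a Laurent polynomial of order one, and $\tilde M^{(\pm1)}$ have rank one.

4.4.3. For $t_1\le|w|\le1/t_1$, both $M$ and $\tilde M$ differ from the polynomial formed with the leading terms in (1.4) by

$$\begin{pmatrix}o(t)&o(1)\\o(1)&o(1/t)\end{pmatrix}.$$

By the Cauchy estimates, the error in $\tilde M^{(0)}$ has this size, and the errors in $\tilde M^{(\pm1)}$ have this size multiplied by $t_1$.

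In particular, the kernel of $\tilde M^{(1)}$ is spanned by a vector $(1,o(t))$, and the range of $\tilde M^{(-1)}$ by a vector $(o(t),1)$. Taking these two vectors as a basis preserves the estimates and gives exactly the form (1.3). ∎

## 5. DUALITY

Let $M$ be one of the matrices (I), (II), with $z_0=0$ and frequency $\ell$. Define the *dual* matrix $\hat M$, of the same form, by

$$\sinh\hat a=\frac1{\sinh b},\quad\sinh\hat b=\frac1{\sinh a},\quad\hat\theta=\theta,\qquad\text{or by}\qquad\hat\lambda=\frac1\lambda,\quad\hat F=-\frac F\lambda.$$

This operation is an involution, and it replaces $\lambda$ by $1/\lambda$.

**Proposition 5.1.** (a) *For each real $z$, there is a linear bijection between the polynomially bounded solutions of $\Psi_{n+1}=M(z+n\ell)\Psi_n$ and the 1-periodic distributions satisfying*

$$-e^{-2\pi iz}\,\hat\Psi(\xi+\ell)=\hat M(\xi)\hat\Psi(\xi).\tag{5.1}$$

*Exponentially decaying solutions correspond exactly to analytic ones.*

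(b) *One has $\rho(\hat M)=\rho(M)$ in case* (I), *and $\rho(\hat M)=\pi-\rho(M)$ in case* (II).

### 5.1. Proof of (a)

On sequences, let $S$ be the shift $(Sf)_n=f_{n+1}$, and let $U$ be multiplication by $w_n=e^{2\pi i(z+n\ell)}$. Then $SU=qUS$. The operators

$$\hat U=-S,\qquad\hat S=-U^{-1}$$

satisfy the same relation. The transform $f\mapsto\sum(-1)^nf_ne^{-2\pi in\xi}$ turns $\hat U$ into multiplication by $e^{2\pi i\xi}$, and $\hat S$ into the operator on the left of (5.1).

So it suffices to pass from $S\Psi=M(U)\Psi$ to $\hat S\hat\Psi=\hat M(\hat U)\hat\Psi$ by a change of unknown which, together with its inverse, is polynomial in $U^{\pm1},S^{\pm1}$.

In case (II), the equation is equivalent to $(S+S^{-1}+\lambda(U+U^{-1}))f=Ff$, and we divide it by $-\lambda$.

In case (I), put $r_a=\tanh a$ and $\tau_a=1/\cosh a$, and define $r_b,\tau_b$ likewise. Write $\Psi=(f,g)$, and let $(f',g')$ be its image under the second factor in (I). Solving the relation given by each factor for its second input, we find that $S\Psi=M(U)\Psi$ is equivalent to

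$$\binom{f'}{g}=\mathcal L\binom f{g'},\qquad\binom f{g'}=\zeta\,\mathcal M\binom{f'}g,\qquad\zeta=e^{i\theta},\tag{5.2}$$

where

$$\mathcal L=\begin{pmatrix}\tau_a&r_aU\\-r_aU^{-1}&\tau_a\end{pmatrix},\qquad\mathcal M=\begin{pmatrix}\tau_bS^{-1}&r_b\\-r_b&\tau_bS\end{pmatrix}.$$

These operators are unitary on $\ell^2$. The solutions thus correspond to the fixed vectors $(f,g')$ of $\zeta\mathcal M\mathcal L$, or equivalently to the fixed vectors $(f',g)$ of $\zeta\mathcal L\mathcal M$.

Define $\hat{\mathcal L}$ and $\hat{\mathcal M}$ by the same formulae with $\hat a,\hat b,\hat U,\hat S$. We have $(r_{\hat a},\tau_{\hat a})=(\tau_b,r_b)$ and $(r_{\hat b},\tau_{\hat b})=(\tau_a,r_a)$. With $\sigma=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$, this gives $\hat{\mathcal M}=\mathcal L\sigma$ and $\hat{\mathcal L}=\sigma^{-1}\mathcal M$. Hence

$$\mathcal L\mathcal M=\hat{\mathcal M}\hat{\mathcal L},\tag{5.3}$$

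which proves (a).

### 5.2. Proof of (b)

In case (II), this is the classical duality for the density of states [AS], combined with its symmetry under $F\mapsto-F$.

In case (I), let $W_K$ be the compression of $W=\mathcal M\mathcal L$ to the sites $0\le n<K$, and let $|\zeta|\le1$. Perform Gaussian elimination in the truncated system (5.2), in the order $f_0,g_0,f_0',g_0',f_1,\dots$. This gives

$$\det(1-\zeta W_K)=\prod_{n=0}^{K-1}(1+r_aw_n^{-1}m_n)(1+\zeta r_bm_n'),\tag{5.4}$$

where

$$m_0=\zeta r_b,\qquad m_n'=\frac{m_n+r_aw_n}{1+r_aw_n^{-1}m_n},\qquad m_{n+1}=\zeta\,\frac{\zeta m_n'+r_b}{1+\zeta r_bm_n'}.$$

All these numbers lie in the unit disc, so each factor in (5.4) has positive real part. The harmonic functions $K^{-1}\arg\det(1-\zeta W_K)$ are therefore bounded by $\pi$.

For $\zeta=e^{i\theta}$, the product (5.4) equals $(\zeta\tau_a\tau_b)^Kg_K/g_0$, where $(f_n,g_n)$ is the orbit of the cocycle with $f_0/g_0=m_0$. So the boundary values of our harmonic functions tend to $\theta-\rho(M)$.

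For $|\zeta|<1$, the same functions tend to

$$-\operatorname{Im}\sum_{k\ge1}\frac{\zeta^k}k\operatorname{Tr}W^k.$$

Here $\operatorname{Tr}$ is the trace per site, that is, the sum of the coefficients of $U^0S^0$ in the diagonal entries. By dominated convergence, this series is the Poisson integral of $\theta-\rho(M)$.

The trace is cyclic and is preserved by the substitution $(U,S)\mapsto(\hat U,\hat S)$. By (5.3), the series is the same for $M$ and $\hat M$. Both rotation numbers are continuous in $\theta$, so they coincide. ∎

## 6. SPECTRAL APPLICATIONS

We now prove Theorem 1.3. Since $N$ is continuous, the preimage under $N$ of a Lebesgue null set has $dN$-measure zero. For almost all $z$, such a set can be disregarded. The same holds for the finite set $\{\Lambda_\varepsilon=0\}$.

### 6.1. The Lyapunov exponent and absolute continuity

Statement 1 follows from (3.4) and Lemma 2.2. It implies the singularity assertion in statement 2.

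The same lemma shows that $T$ is subcritical when $E\in\Sigma$ and $\Lambda_\varepsilon(E)<0$. For $dN$-almost all such $E$, the rotation number is Diophantine, and Theorem R(a) shows that all solutions are bounded. This proves statement 2.

### 6.2. Localization

Let $\omega$ be Diophantine and $\Lambda_\varepsilon(E)>0$. Take $M$ from Theorem 1.1. By (2.4) and Proposition 5.1(b), $\rho(\hat M)$ is Diophantine for $dN$-almost all $E$. Fix such an energy.

The cocycle $\hat M$ is not uniformly hyperbolic, and its coupling is less than 1. So it is subcritical. By Theorem R(b), an analytic 2-periodic matrix $G$ conjugates it to a constant $\operatorname{diag}(e^{i\vartheta},e^{-i\vartheta})$.

Let $z$ be arbitrary, and let $\psi$ be a polynomially bounded solution of $H_z\psi=E\psi$. By Lemma 2.3 and Proposition 5.1(a), it gives a distribution $\hat\Psi$ satisfying (5.1), with $z-z_0$ in place of $z$.

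Each component of $G^{-1}\hat\Psi$ is multiplied by a constant under translation by the irrational number $\ell$. So it has at most one nonzero Fourier coefficient. Hence $\hat\Psi$ is analytic, and $\psi$ decays exponentially.

For almost all $z$, the spectral measure on $\{\Lambda_\varepsilon\ge0\}$ is therefore carried by eigenvalues with exponentially decaying eigenfunctions. This proves statement 3.

### 6.3. Cantor structure

Here $\omega$ is any irrational number. Suppose that $\Sigma\cap J$ contains an open interval $I$. We may assume that $\Lambda_\varepsilon\neq0$ on $I$. Let $D$ be a small disc centered at $E_*\in I$, with $D\cap\mathbb R\subset I$, and let $y_*$ be as in section 3.

6.3.1. Let $X(\varphi)$ be a real traceless matrix trigonometric polynomial, and consider the cocycle $Te^{sX}$. For real $E$ and $s$, it acts on the real projective line. By Sturm's theory, the derivative of this action in $E$ has a fixed sign and is bounded away from zero. The derivative in $s$ is bounded.

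As in [AK], the Cauchy–Riemann equations then show that the cocycle maps a closed half-plane of $\mathbb{CP}^1$ into its interior, provided that $s$ and $\operatorname{Im}E$ are small and

$$|\operatorname{Im}s|<c\operatorname{Im}E,\qquad c=c(X)>0.\tag{6.1}$$

So it is uniformly hyperbolic there.

At $s=0$, the image of the half-plane stays at distance at least a constant times $|\operatorname{Im}E|$ from its boundary. Hence the stable projection of $T$ satisfies

$$\|\Pi(E,\varphi)\|\le C/|\operatorname{Im}E|,\qquad E\in D\setminus\mathbb R,\quad\varphi\in\mathbb R.\tag{6.2}$$

For non-real $E$, the stable multiplier is the exponential of the integral of a Weyl function over $[0,1]$. Its winding number is thus zero, and $L(E,y)$ is constant near $y=0$.

6.3.2. Let $\Pi_k(E)$ be the Fourier coefficients of $\Pi$. Let $\Pi^\pm$ be the stable projections at heights $\pm y_*$. By Proposition 3.1 and its complex conjugate, their Fourier coefficients $\Pi_k^\pm$ are holomorphic in all of $D$. For $E\in D\setminus\mathbb R$, put

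$$F_k=\operatorname{sgn}(\operatorname{Im}E)\cdot\begin{cases}\Pi_k-\frac12\delta_{k0}\,\mathrm{Id}&\text{if }\Lambda_\varepsilon<0\text{ on }I,\\[2pt] \Pi_k-\frac12(\Pi_k^++\Pi_k^-)&\text{if }\Lambda_\varepsilon>0\text{ on }I.\end{cases}$$

**Lemma 6.1.** *Each $F_k$ extends holomorphically to $D$.*

*Proof.* Write $A=Te^{sX}$. In the two cases, set respectively

$$u(E,s)=L(A,0),\qquad u(E,s)=L(A,0)-\tfrac12\big(L(A,y_*)+L(A,-y_*)\big)+y_*.$$

For small $s$, the cocycle $A$ remains uniformly hyperbolic at heights $\pm y_*$, and $L(A,\cdot)$ has slopes $\pm1$ there. By convexity, $u\ge0$. The function $u$ is pluriharmonic in the region (6.1). By statement 1, $u(E,0)=0$ on $I$.

Being nonnegative and upper semicontinuous, $u(\cdot,0)$ tends to zero at $I$. So its restriction to $\operatorname{Im}E>0$ extends across $I$ as an odd harmonic function.

We claim that the derivative $\partial_su(E,0)$, taken along real $s$, tends to zero as $E$ approaches $I$ from above. Let $e_j+i\eta_j$ tend to a point of $I$, with $e_j$ real and $\eta_j>0$. Consider

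$$u_j(\zeta,\sigma)=\eta_j^{-1}u(e_j+\eta_j\zeta,\;\eta_j\sigma).$$

These functions are nonnegative and pluriharmonic on domains exhausting the tube $|\operatorname{Im}\sigma|<c\operatorname{Im}\zeta$. Moreover, $u_j(\zeta,0)\to\kappa\operatorname{Im}\zeta$ for some $\kappa\ge0$. By Harnack's inequality, they form a normal family. Let $u_\infty$ be any limit.

Fix a real $\sigma$. Harnack's inequality for $u_\infty(iR,\cdot)$ in the disc of radius $cR$ gives $u_\infty(iR,\sigma)/R\to\kappa$ as $R\to\infty$. The Herglotz representation of the nonnegative harmonic function $u_\infty(\cdot,\sigma)$ then yields

$$u_\infty(\zeta,\sigma)\ge\kappa\operatorname{Im}\zeta=u_\infty(\zeta,0).$$

Thus $\partial_\sigma u_\infty(i,0)=0$, and the claim follows.

By (2.2), for $\operatorname{Im}E>0$,

$$\partial_su(E,0)=-\operatorname{Re}f_X(E),\qquad f_X=\sum_k\operatorname{tr}(F_kX_{-k}).$$

The definition of $F_k$ gives $f_X(\bar E)=-\overline{f_X(E)}$. By the claim and the reflection principle, $f_X$ is holomorphic in $D$. Since the $F_k$ are traceless and $X$ is arbitrary, the lemma follows. ∎

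Fix a non-real point $E'$ near $E_*$ and a circle $\Gamma\subset D$ centered at $E'$ and enclosing $E_*$. Denote the mean over $\Gamma$ by $\langle\cdot\rangle$. Since $E_*\in\operatorname{supp}dN$,

$$L(E')<\langle L\rangle.\tag{6.3}$$

We shall contradict (6.3) in both cases.

6.3.3. *The case $\Lambda_\varepsilon<0$.* Put $r(E)=L(E)-\operatorname{Re}g_0(E)$. For non-real $E\in D$, the function $L(E,\cdot)$ has slope 0 near 0 and slope 1 near $y_*$. By (3.4), its only corner between these heights is at $y=r(E)$.

Thus $T$ is uniformly hyperbolic, and $\Pi$ is holomorphic, for $0\le\operatorname{Im}\varphi<r(E)$. The projection $\Pi$ extends to no higher strip. Otherwise it would remain an invariant projection there, and $L(E,\cdot)$ would be the modulus of an affine function, hence constant, beyond $r(E)$. Therefore

$$\limsup_{k\to+\infty}k^{-1}\log\|F_{-k}(E)\|=-r(E),\qquad E\in D\setminus\mathbb R.$$

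The functions $k^{-1}\log\|F_{-k}\|$ are subharmonic in $D$ by Lemma 6.1. By (6.2), they have a common integrable majorant on $\Gamma$. The mean value inequality and Fatou's lemma give $r(E')\ge\langle r\rangle$. As $\operatorname{Re}g_0$ is harmonic, this contradicts (6.3).

6.3.4. *The case $\Lambda_\varepsilon>0$.* We have $L(E_*,\pm y_*)=L(E_*)+y_*$. So $D$ may be assumed small enough that

$$L(E,\pm y_*)\ge L(E)+y_*/2,\qquad E\in D.\tag{6.4}$$

Let $T_{n,j}$ be the Fourier coefficients of the entire function $T_n$, and set

$$F_{n,k}=\sum_jT_{n,k-j}F_j.$$

By (6.2) and the subharmonicity of $\log\|F_j\|$, we have $\|F_j\|\le Ce^{|j|y_*}$ on compact subsets of $D$. So $F_{n,k}$ is holomorphic in $D$.

For non-real $E$, it equals, up to sign, the $k$-th Fourier coefficient of $T_n\Pi$ minus the half-sum of those of $T_n\Pi^\pm$. By (6.4), for $|k|\le n/4$, the last two coefficients are bounded by $e^{-nL(E)-ny_*/4+o(n)}$. Hence

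$$\|F_{n,k}(E)\|\le e^{-nL(E)+o(n)},\qquad|k|\le n/4,\quad E\in D\setminus\mathbb R.\tag{6.5}$$

At $E=E'$, one has $\|T_n\Pi\|=e^{-nL(E')+o(n)}$ uniformly in a fixed strip around $\mathbb R$. The harmonics with $|k|>n/4$ are therefore exponentially small in comparison with $e^{-nL(E')}$. So there are integers $k_n$ with $|k_n|\le n/4$ and

$$\|F_{n,k_n}(E')\|\ge e^{-nL(E')-o(n)}.\tag{6.6}$$

The functions $n^{-1}\log\|F_{n,k_n}\|$ are subharmonic. On $\Gamma$, they are bounded above by $C+\log^+(1/|\operatorname{Im}E|)$. By (6.5), (6.6) and Fatou's lemma, $L(E')\ge\langle L\rangle$. This contradicts (6.3) and proves statement 4.

### 6.4. Opening of the gaps

6.4.1. Call a cocycle *extremal* if it is a local extremum of $\rho$ among continuous real cocycles. These are the locked and semi-locked cocycles of [ABD]. The property is invariant under conjugacy.

Suppose that the second iterate of a family $A_s$ acts on the projective line strictly monotonically in $s$. Then $A_0$ is extremal if and only if $\rho(A_s)$ is constant on a one-sided neighborhood of $s=0$. One implication follows from the monotonicity of $\rho(A_s)$. For the other, fix a small $s>0$. The lifted second iterate of any cocycle close enough to $A_0$ lies between those of $A_{-s}$ and $A_s$.

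This criterion applies to (I) as a function of $\theta$, and to (II) as a function of $F$. By Proposition 5.1(b), $M$ is extremal if and only if $\hat M$ is.

The criterion also shows that a constant parabolic matrix other than $\pm\mathrm{Id}$ is extremal. Indeed, multiplying it by a small rotation of the appropriate sign makes it hyperbolic.

6.4.2. Let $E_*$ be as in statement 5, and take $M$ from Theorem 1.1. Let $M'$ be whichever of $M,\hat M$ has coupling less than 1. By (2.4), $\rho(M')$ is resonant. We claim that $M'$ is extremal.

This is clear if $M'$ is uniformly hyperbolic. Otherwise it is subcritical, and Theorem R(b) conjugates it to a non-hyperbolic constant $K$. If $K$ is elliptic, its angle is resonant, and a further conjugacy reduces it to $\pm\mathrm{Id}$. So it remains to exclude $K=\pm\mathrm{Id}$.

In that case, take the columns of the conjugacy, multiplied by $e^{i\pi\xi}$ if they are antiperiodic. They are two independent analytic solutions of (5.1), with $M'$ in place of $\hat M$ and with the same real $z$. By Proposition 5.1(a), the recurrence defined by the dual of $M'$ has two independent decaying solutions. This is impossible, since their determinant is constant. Hence $M'$ and $M$ are extremal.

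6.4.3. Let $C$ be the real matrix of Cauchy data at $E_*$ constructed in section 4. For real $E$ near $E_*$, put

$$X_E=\log\big(T_E(0)T_{E_*}(0)^{-1}\big),\qquad C_E(z)=e^{zX_E}C(z),\quad0\le z\le1.$$

Extend $C_E$ to $\mathbb R$ by the first relation (2.3). We obtain a continuous family of monodromy matrices $M_E$, and $M_{E_*}$ is extremal.

By (2.4), the function $\rho(M_E)\mp\pi\ell N(E)$ takes values in a countable set. Being continuous, it is constant. So the monotone function $N$ has a local extremum at $E_*$, and is therefore constant on one side of $E_*$. Thus $E_*$ is an end of an open gap. Theorem 1.3 is proved. ∎
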